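\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\TV}{\mathrm{D}_{\mathrm{TV}}}
\newcommand{\polylog}{\operatorname{polylog}}

\title{Sampling Sparse Regression Posteriors\\ from a Near-Linear Number of Measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

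\begin{abstract}
We show that the spike-and-slab posterior of sparse linear regression can be sampled in polynomial time, in total variation, from a number of measurements that is nearly linear in the sparsity. For $d$ coefficients and expected sparsity $k$, it suffices to take $O(k\log(ed/k)\log d+\log^3 d)$ Gaussian measurements, with no condition on the strength of the signal. The best earlier bound that we know grows as $k^{3/2}$. The algorithm is Glauber dynamics with a decreasing noise level. It also works for approximately sparse product priors of any shape, and for restricted isometries with constant $c/\log d$.

The proofs approximate the pair interactions by the Lorentzian kernel of Guo, Spielman and Zhang. We show that a two-site Alexandrov--Fenchel inequality only needs to hold at the planted vector.
\end{abstract}

\section{Introduction}

Kumar, Sarkar, Tian and Zhu~\cite{KSTZ25} gave a polynomial-time algorithm that solves the following problem at every signal-to-noise ratio, with far fewer measurements than unknowns. A vector $\theta\in\R^d$ has independent coordinates $\theta_i\sim\nu_i$. We are given a matrix $X\in\R^{n\times d}$ with columns $x_1,\dots,x_d$ and the measurements
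\[
y=X\theta+\sigma\xi,\qquad \xi\sim N(0,I_n),
\]
where $X$, $\theta$ and $\xi$ are independent. The task is to sample from the posterior
\begin{equation}\label{eqn:posterior}
\mu(d\theta)\propto\exp\left(-\frac{\|y-X\theta\|^2}{2\sigma^2}\right)\prod_{i=1}^d\nu_i(d\theta_i).
\end{equation}
The main example is the \emph{spike-and-slab} prior $\nu_i=(1-q_i)\delta_0+q_iN(0,1)$ with $\sum_iq_i\le k$, the standard model of Bayesian variable selection~\cite{MB88,GM93}.

Estimating a $k$-sparse vector takes $O(k\log(ed/k))$ Gaussian measurements~\cite{CRT06}. The sampler of~\cite{KSTZ25} needs $k^3\polylog d$ of them. A sequel~\cite{KSTZ26} lowers this to $k^{3/2}\polylog d$, which is the best bound known to us. These works leave open whether sampling, like estimation, can be done with $k\polylog d$ measurements.

We show that it can, and that the usual Glauber dynamics (the Gibbs sampler) does it when the noise is lowered gradually. Choose noise levels $\sigma_1>\dots>\sigma_N=\sigma$. Set $y_N=y$, and form noisier copies of the data by
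\begin{equation}\label{eqn:noising}
y_{j-1}=y_j+(\sigma_{j-1}^2-\sigma_j^2)^{1/2}g_j,
\end{equation}
where the $g_j$ are independent standard Gaussian vectors. Let $\mu_j$ be \eqref{eqn:posterior} with $(y_j,\sigma_j)$ in place of $(y,\sigma)$. The \emph{annealed dynamics} starts from a sample of the prior and, for $j=1,\dots,N$, runs $T$ steps of the Glauber dynamics for $\mu_j$. Section~\ref{sec:noise} gives the parameters.

We assume only that, for an integer $1\le k\le d$ and a number $R\ge3$,
\begin{equation}\label{eqn:prior}
\sum_{i=1}^d\E\min\{1,\theta_i^2/\sigma^2\}\le k
\qquad\text{and}\qquad
\max_i\E|\theta_i/\sigma|^{1/2}\le R.
\end{equation}
The first condition holds for every $\sigma$ if the expected number of nonzero coordinates is at most $k$. The second one only determines the starting noise level. For a target error $0<\delta\le1/2$, put
\[
\ell=\left\lceil C_0\log\frac{nd\log R}{\delta}\right\rceil,
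\]
where $C_0$ is a large absolute constant. In the regime of interest, $\ell=O(\log d)$. Here is our first result.

\begin{theorem}\label{thm:gaussian}
There is an absolute constant $C_1$ for which the following holds. Assume \eqref{eqn:prior}, let $X$ have independent $N(0,1/n)$ entries, and let
\[
n\ge C_1\,\ell\left(k\log\frac{ed}{k}+\ell^2\right).
\]
Then the annealed dynamics makes $O\big(d(n+\ell)\ell^2(\ell+\log R)\big)$ single-coordinate updates, and the law $\widehat\mu$ of its output given $(X,y)$ satisfies
\[
\E\,\TV(\widehat\mu,\mu)\le\delta .
\]
\end{theorem}

An update costs $O(n)$ arithmetic operations and one draw from a one-dimensional distribution proportional to $e^{bt-at^2}\nu_i(dt)$. For the spike-and-slab prior this distribution is an explicit mixture of $\delta_0$ and a Gaussian, and we may take $R=\max\{3,\sigma^{-1/2}\}$. This gives the following guarantee.

\begin{corollary}\label{cor:slab}
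For every $a\ge1$ there is a constant $C_a$ such that, if $d\ge2$, $\sigma\ge\exp(-d^a)$ and
\[
C_a\left(k\log\frac{ed}{k}\,\log d+\log^3d\right)\le n\le d^a,
\]
then the spike-and-slab posterior with a Gaussian design can be sampled with expected total variation error $d^{-a}$ in $O_a\big(n^2d\log^2d\cdot\log(d+1/\sigma)\big)$ arithmetic operations.
\end{corollary}

The lower bound on $\sigma$ only asks that it can be written with polynomially many bits.

\begin{remark}
For $k\ge\log d$, the bound in Corollary~\ref{cor:slab} is a factor $O(\log d)$ above the $k\log(ed/k)$ measurements used by polynomial-time estimators. We do not know whether this last factor can be removed.
\end{remark}

The design does not have to be random. Call $X$ an \emph{$(s,\kappa)$-restricted isometry} if $\big|\|Xb\|^2-\|b\|^2\big|\le\kappa\|b\|^2$ for all $b$ with at most $s$ nonzero entries.

\begin{theorem}\label{thm:rip}
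There is an absolute constant $c_1>0$ such that, under \eqref{eqn:prior}, the conclusion of Theorem~\ref{thm:gaussian} holds for every fixed $\big(2(k+\ell),\,c_1/\ell\big)$-restricted isometry $X$.
\end{theorem}

When $\ell=O(\log d)$, random sign matrices and random sets of rows of a Hadamard matrix, suitably scaled, have this property with $n=k\polylog d$~\cite{BDDW08,RV08}. Neither theorem asks for a log-concave, continuous or exactly sparse prior. They cover discrete slabs, Cauchy slabs, and the horseshoe prior~\cite{CPS10} with global scale $\sigma k/d$, for which the sum in \eqref{eqn:prior} is $O(k)$.

Among other earlier results, Yang, Wainwright and Jordan~\cite{YWJ16} proved rapid mixing for a truncated sparsity prior, under conditions that make the posterior concentrate on one support. Montanari and Wu~\cite{MW24} gave a sampler for the regime in which $n$ is at least a constant multiple of $d$.

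The kernel by which we approximate the pair interactions comes from Guo, Spielman and Zhang~\cite{GSZ26}. They study spin systems with interactions $1-\ip{v}{v'}$, a kernel with at most one positive eigenvalue. They apply the discrete Alexandrov--Fenchel inequality of Lee, Oh and Seo~\cite{LOS25} to two extra sites, one holding the zero vector and the other a signed selection vector. Changing the lengths of the vectors while keeping their mutual inner products then yields a spectral gap. Our Bochner-type argument can be phrased in similar terms for \eqref{eqn:posterior}, where the kernel has that form only approximately and only at typical configurations. Theorem~\ref{thm:gaussian} is proved at the end of Section~\ref{sec:glauber}, and Theorem~\ref{thm:rip} in Section~\ref{sec:general}.

\section{Preliminaries}

The letter $C$ and the notation $O(\cdot)$ stand for absolute constants, which do not depend on $C_0$, $C_1$, $c_0$ or $c_1$. We set
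\[
\eps=e^{-\ell/2},
\]
and take $C_0$ large enough that $\ell\ge10$ and $d\le1/\eps$.

Let $\mu$ be a measure of the form \eqref{eqn:posterior}, or the prior. Let $P_i$ be conditional expectation given all coordinates except the $i$th. The Glauber dynamics is $P=\frac1d\sum_iP_i$. We write
\[
\cL=\sum_{i}(I-P_i)=d(I-P)
\qquad\text{and}\qquad
\cE_\mu(f)=\ip{f}{\cL f}_\mu=\sum_i\|f-P_if\|_\mu^2 .
\]
The $P_i$ are orthogonal projections in $L^2(\mu)$, so the spectrum of $P$ lies in $[0,1]$. At a configuration $\theta$, let $p_i=p_i^\theta$ be the law of the \emph{displacement} of $\theta_i$ when that coordinate is resampled. Then
\begin{equation}\label{eqn:dirichlet}
\cE_\mu(f)=\frac12\sum_i\E_\mu\int\big(f(\theta+ue_i)-f(\theta)\big)^2\,p_i(du).
\end{equation}
In particular, $\cE_\mu(\one_{A\cup A'})\le\cE_\mu(\one_A)+\cE_\mu(\one_{A'})$.

We will repeatedly use Bayes' rule in the following form. If $\mu$ is the posterior given some data, and the set $A$ is determined by those data, then
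\begin{equation}\label{eqn:bayes}
\E\,\mu(A)=\Pr[\theta\in A],
\end{equation}
where $\theta$ is the \emph{planted} vector that generated the data.

Apart from standard Gaussian and $\chi^2$ tail bounds and the Efron--Stein inequality, we need one outside result.

\begin{theorem}[Koltchinskii and Lounici~\cite{KL17}]\label{thm:KL}
Let $\widehat\Sigma=\frac1m\sum_{a=1}^mh_ah_a^T$, where the $h_a$ are independent $N(0,\Sigma)$ vectors. Let $t\ge1$ and $Q=(\operatorname{tr}\Sigma+t\|\Sigma\|)/m$. With probability at least $1-e^{-t}$,
\[
\|\widehat\Sigma-\Sigma\|\le C\big(\sqrt{\|\Sigma\|\,Q}+Q\big).
\]
\end{theorem}

\section{Motivating the analysis}

This section is informal, and the proofs do not depend on it. Take $\sigma=1$. Moving coordinates $i$ and $j$ by $u$ and $v$ changes the weight of a configuration by two single-site factors and the interaction
\[
\exp(-\ip{ux_i}{vx_j})\approx1-\ip{ux_i}{vx_j}.
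\]
The right-hand side is the kernel of~\cite{GSZ26}. Their theorem needs vectors of norm less than $1$, and a coordinate near the detection threshold jumps by about $\sqrt{\log d}$. However, only inner products of distinct columns matter, so we may replace $x_i$ by any $w_i$ with the same mutual inner products. Also, $uw_i$ only has to be short in mean square. The coordinates that rarely move can therefore be given long vectors, and this leaves room to give short vectors to the others.

How much a coordinate moves depends on the configuration. At the planted vector the residual $y-X\theta$ is pure noise, so each $p_i$ comes from a scalar Gaussian channel and is easy to control. By \eqref{eqn:bayes}, the same then holds at most configurations.

An inequality for most configurations shows that the dynamics quickly stops making progress. It does not rule out two distant modes of comparable mass. We exclude those by following one well-connected set as the noise decreases. The posterior is a martingale, so the mass that we discard along the way does not grow in expectation.

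\section{Handling small noise}\label{sec:noise}

Annealing along artificially noised measurements was used by Xun, Gupta and Price~\cite{XGP25} for Langevin dynamics. Our schedule is
\[
\tau=\frac1{1200\,\ell(n+\ell)},\qquad \sigma_j=\sigma(1+\tau)^{(N-j)/2},\qquad T=2d\ell,
\]
where $N$ is the least integer with $\sigma_1\ge\sigma R^2e^{4\ell}$. Thus $N=O\big(\ell(n+\ell)(\ell+\log R)\big)$, and $NT$ is the number of updates stated in Theorem~\ref{thm:gaussian}.

Let $\mu_0$ be the prior, and let $\cF_j$ be the $\sigma$-algebra generated by $X,y_1,\dots,y_j$. The vectors $y_1,\dots,y_{j-1}$ are obtained from $y_j$ by adding independent noise, so $\mu_j$ is the law of $\theta$ given $\cF_j$.

Call two probability measures $\mu$ and $\mu'$ \emph{close} if, for every measurable $f$ with values in $[0,1]$,
\[
\E_\mu f\le2\E_{\mu'}f+\eps\qquad\text{and}\qquad \E_{\mu'}f\le2\E_\mu f+\eps .
\]

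\begin{lemma}\label{lem:close}
In the setting of Theorem~\ref{thm:gaussian} or Theorem~\ref{thm:rip}, for each $1\le j\le N$, the measures $\mu_{j-1}$ and $\mu_j$ are close except with probability $O(d\eps)$.
\end{lemma}

\begin{proof}
Given $\cF_{j-1}$, observing $y_j$ is equivalent to observing $z=\psi(\theta)+g$, where $g$ is a standard Gaussian vector independent of $(\theta,\cF_{j-1})$ and
\[
\psi(\theta)=\frac{X\theta}{\sigma_1}\quad(j=1),\qquad
\psi(\theta)=\frac{\sqrt\tau\,(X\theta-y_{j-1})}{\sigma_{j-1}}\quad(j\ge2).
\]
For $j=1$, take $z=y_1/\sigma_1$. For $j\ge2$, put $h=\tau/(1+\tau)$. Given $(\theta,\cF_{j-1})$, the vector $y_j-y_{j-1}$ has law $N\big(h(X\theta-y_{j-1}),\,h\sigma_j^2I\big)$, so we take $z=(y_j-y_{j-1})/(\sqrt h\,\sigma_j)$.

We claim that $\|\psi(\theta)\|^2\le1/(400\ell)$ except with probability $O(de^{-\ell})$. For $j\ge2$, this holds because $\|\psi(\theta)\|^2$ is distributed as $\tau\chi_n^2$ and $\Pr[\chi^2_n>2n+3\ell]\le e^{-\ell}$. For $j=1$, Markov's inequality and \eqref{eqn:prior} give $\Pr[|\theta_i|>\sigma R^2e^{2\ell}]\le e^{-\ell}$, and in both settings $\Pr[\|x_i\|>2]\le e^{-\ell}$. If none of these events occurs, then $\|\psi(\theta)\|\le2de^{-2\ell}$, which is small enough.

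The density of $\mu_j$ with respect to $\mu_{j-1}$ is proportional to $e^{H}$, where
\[
H(\theta')=\ip{\psi(\theta')}{z}-\tfrac12\|\psi(\theta')\|^2 .
\]
Let $\theta'$ be either $\theta$ itself or a conditionally independent sample from $\mu_{j-1}$. In both cases $\theta'$ is independent of $g$ and satisfies the claim. So, except with probability $O(de^{-\ell})$,
\[
|H(\theta')|\le\frac{\sqrt{2\ell}}{20\sqrt\ell}+\frac{3}{2}\cdot\frac1{400\ell}\le0.1 .
\]
Thus $A=\{|H|\le0.1\}$ satisfies $\E[\mu_j(A^c)+\mu_{j-1}(A^c)]=O(de^{-\ell})$. Except with probability $O(d\eps)$, both masses are at most $\eps<0.1$. In that case the density varies by a factor of at most $e^{0.2}$ on $A$, and its $\mu_{j-1}$-average over $A$ lies in $[0.9,1/0.9]$. It therefore lies in $[1/2,2]$ on $A$, and the two measures are close.
\end{proof}

Dividing $\theta$ and $y_j$ by $\sigma_j$ turns $\mu_j$ into a posterior with unit noise. As $\sigma_j\ge\sigma$, the first condition in \eqref{eqn:prior} still holds with the same $k$. So we take $\sigma=1$ in Sections~\ref{sec:AF} and~\ref{sec:planted}, and their results apply to every $\mu_j$ with $j\ge1$.

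\section{A discrete Alexandrov--Fenchel inequality for the posterior}\label{sec:AF}

Fix $X$ and $y$, and write $G_{ij}=\ip{x_i}{x_j}$. At a configuration $\theta$, define
\[
S_i=\frac1d+\int u^2\,p_i(du).
\]
Let $c_0\le10^{-3}$ be a sufficiently small positive absolute constant.

\begin{definition}\label{def:good}
A configuration $\theta$ is \emph{good} if it satisfies the following conditions.
\begin{enumerate}
\item[(G1)] For all $i$, $\int e^{u^2/32}\,p_i(du)\le e^\ell$.
\item[(G2)] For all $i$, $\max_{j\ne i}|G_{ij}|\le c_0/\ell$ and $\sum_{j\ne i}G_{ij}^2S_j\le c_0/\ell$.
\item[(G3)] There are vectors $w_1,\dots,w_d$ with $\ip{w_i}{w_j}=G_{ij}$ for $i\neq j$ and $S_i\|w_i\|^2\le1/8$ for all $i$.
\end{enumerate}
\end{definition}

By Jensen's inequality, (G1) implies $S_i\le33\ell$. Let $M$ be the matrix with zero diagonal and off-diagonal entries $\sqrt{S_iS_j}\,G_{ij}$. Then (G3) holds whenever $M\succeq-I/8$, because we can write $M+I/8$ as the Gram matrix of vectors $\sqrt{S_i}\,w_i$.

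The goal of this section is the following inequality.

\begin{proposition}\label{prop:curvature}
Let $\mathcal B$ be the set of configurations that are not good. For every measurable $f:\R^d\to[0,1]$,
\[
\|\cL f\|_\mu^2\ge\tfrac12\cE_\mu(f)-d^2\big(e^{-\ell}+\mu(\mathcal B)\big).
\]
\end{proposition}

We first introduce the kernel. For $i\ne j$, condition on the coordinates other than $i$ and $j$, and let $F(a,b)$ be the likelihood when these two coordinates equal $a$ and $b$. Their conditional law has density
\begin{equation}\label{eqn:Gamma}
\Gamma(a,b)=\frac{F(a,b)\iint F\,d\nu_i\,d\nu_j}{\int F(a,\cdot)\,d\nu_j\int F(\cdot,b)\,d\nu_i}
\end{equation}
with respect to the product of its marginals. Put $\gamma_{ij}(u,v)=\Gamma(\theta_i+u,\theta_j+v)$. Let $\bar u$ and $\bar v$ be the means of $p_i$ and $p_j$, and write
\[
\tilde u=u-\bar u,\qquad \tilde v=v-\bar v,\qquad U=u^2+S_i,\qquad W=v^2+S_j .
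\]
We call the set $\{(u,v):u^2\le128\ell,\ v^2\le128\ell\}$ the \emph{box}. The next lemma says that, on the box, $\gamma_{ij}$ is the kernel of~\cite{GSZ26} up to second order.

\begin{lemma}\label{lem:expand}
If $\theta$ is good and $(u,v)$ is in the box, then
\[
\big|\gamma_{ij}(u,v)-(1-G_{ij}\tilde u\tilde v)\big|\le CG_{ij}^2\,UW
\qquad\text{and}\qquad \gamma_{ij}(u,v)\le2 .
\]
\end{lemma}

\begin{proof}
Write $G=G_{ij}$. The joint conditional law of the two displacements is proportional to $e^{-Guv}p_i(du)p_j(dv)$. Substituting this into \eqref{eqn:Gamma} and centering the exponents gives
\[
\gamma_{ij}(u,v)=e^{-G\tilde u\tilde v}\,\frac{Z_0}{Z_1(u)Z_2(v)},
\]
where
\[
Z_0=\iint e^{-G(uv-\bar u\bar v)}\,dp_i\,dp_j,\qquad
Z_1(u)=\int e^{-Gu\tilde v}\,p_j(dv),\qquad
Z_2(v)=\int e^{-G\tilde uv}\,p_i(du).
\]

Put $\widehat U=Ue^{|G|U}$ and $\widehat W=We^{|G|W}$. If $u^2\le128\ell$, then $U\le161\ell$ and $\widehat U\le2U$. If $u^2>128\ell$, then $U\le2u^2$ and
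$\widehat U\le Ce^{u^2/64}\le Ce^{-2\ell}e^{u^2/32}$.
By (G1) and $e^{-\ell}\le1/d\le S_i$,
\begin{equation}\label{eqn:Uhat}
\int\widehat U\,dp_i\le4S_i+Ce^{-\ell}\le CS_i .
\end{equation}
The same bounds hold for $\widehat W$.

Let $t$ be any of $\tilde u\tilde v$, $u\tilde v$, $\tilde uv$ and $uv-\bar u\bar v$. Then $|t|\le2\sqrt{UW}\le U+W$, so for all real $u$ and $v$,
\begin{equation}\label{eqn:taylor}
0\le e^{-Gt}-1+Gt\le2G^2\,\widehat U\,\widehat W .
\end{equation}
The linear term $Gt$ integrates to zero in each of $Z_0$, $Z_1$ and $Z_2$. By \eqref{eqn:Uhat}, and because $S_i\le U$ and $S_j\le W$, all three lie in $[1,\,1+CG^2UW]$ on the box. Hence
\[
\left|\frac{Z_0}{Z_1Z_2}-1\right|\le(Z_0-1)+(Z_1-1)+(Z_2-1)\le CG^2UW .
\]
On the box $|G\tilde u\tilde v|\le322c_0$, so $e^{-G\tilde u\tilde v}\le2$. Together with \eqref{eqn:taylor} for $t=\tilde u\tilde v$, this proves the first bound. It implies $|\gamma_{ij}-1|\le Cc_0$, which gives the second when $c_0$ is small.
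\end{proof}

Away from the box, or at other configurations, $\gamma_{ij}$ may be large. We truncate it symmetrically. Let $\gamma^*_{ij}(u,v)=\gamma_{ij}(u,v)$ if $\gamma_{ij}\le2$ at all four points of $\{0,u\}\times\{0,v\}$, and let $\gamma^*_{ij}(u,v)=0$ otherwise. Then $|1-\gamma^*_{ij}|\le1$ always, and $\gamma^*_{ij}=\gamma_{ij}$ on the box when $\theta$ is good.

The role of the signed selection vector of~\cite{GSZ26} is played by functions $\phi_1,\dots,\phi_d:\R\to[-1,1]$. Write
\[
\bar\phi_i=\int\phi_i\,dp_i,\qquad \|\phi_i\|^2=\int\phi_i^2\,dp_i,\qquad
\cV(\phi)=\sum_{i\ne j}\iint\gamma^*_{ij}(u,v)\,\phi_i(u)\phi_j(v)\,dp_i\,dp_j .
\]

\begin{lemma}\label{lem:AF}
If $\theta$ is good, then
\begin{equation}\label{eqn:AF}
\Big(\sum_i\bar\phi_i\Big)^2\ge\cV(\phi)+\sum_i\bar\phi_i^{\,2}-\frac14\sum_i\|\phi_i\|^2-d^2e^{-\ell}.
\end{equation}
For every $\theta$, the same inequality holds with $d^2$ in place of $d^2e^{-\ell}$.
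\end{lemma}

\begin{proof}
The second statement follows from $|1-\gamma_{ij}^*|\le1$. For the first, take the vectors of (G3) and define, for all $i$ and $j$ including $i=j$,
\[
B_{ij}=\iint\big(1-\ip{\tilde uw_i}{\tilde vw_j}\big)\,\phi_i(u)\phi_j(v)\,p_i(du)\,p_j(dv).
\]
With $b_i=\int\tilde u\,\phi_i\,dp_i$, we have
\begin{equation}\label{eqn:lorentz}
\Big(\sum_i\bar\phi_i\Big)^2-\sum_{i,j}B_{ij}=\Big\|\sum_ib_iw_i\Big\|^2\ge0 .
\end{equation}
This is the two-site Alexandrov--Fenchel inequality, with one selection vector on the zero vector and the other equal to $\phi$.

By Cauchy--Schwarz, $b_i^2\le S_i\|\phi_i\|^2$. So the diagonal terms satisfy
\begin{equation}\label{eqn:diag}
B_{ii}=\bar\phi_i^{\,2}-b_i^2\|w_i\|^2\ge\bar\phi_i^{\,2}-\tfrac18\|\phi_i\|^2 .
\end{equation}

For $i\ne j$, we compare $B_{ij}$ with the $(i,j)$ term of $\cV(\phi)$. The integral of $U^2$ over $\{u^2\le128\ell\}$ is at most $322\ell S_i$. By Lemma~\ref{lem:expand} and Cauchy--Schwarz, the box contributes at most
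\[
C\ell\,G_{ij}^2\sqrt{S_iS_j}\,\|\phi_i\|\|\phi_j\|\le C\ell\,G_{ij}^2\big(S_j\|\phi_i\|^2+S_i\|\phi_j\|^2\big)
\]
to the difference. By (G2), these bounds sum to at most $Cc_0\sum_i\|\phi_i\|^2\le\frac18\sum_i\|\phi_i\|^2$.

By (G1), the complement of the box has $p_i\otimes p_j$-measure at most $2e^{-3\ell}$. There the kernels differ by at most $1+|G_{ij}\tilde u\tilde v|$. As $|G_{ij}|\sqrt{S_iS_j}\le1$, this region contributes at most $2e^{-3\ell}+(2e^{-3\ell})^{1/2}\le e^{-\ell}$. We conclude that
\[
\sum_{i\ne j}B_{ij}\ge\cV(\phi)-\frac18\sum_i\|\phi_i\|^2-d^2e^{-\ell}.
\]
Combining this with \eqref{eqn:lorentz} and \eqref{eqn:diag} proves the lemma.
\end{proof}

We integrate \eqref{eqn:AF} using the symmetrization from the discrete Bochner identity of Boudou, Caputo, Dai Pra and Posta~\cite{BCDP06}. See~\cite{KKO13,GJMPPS26} for its use with other repulsive interactions.

\begin{proof}[Proof of Proposition~\ref{prop:curvature}]
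Take $\phi_i(u)=f(\theta+ue_i)-f(\theta)$. Then $\bar\phi_i=P_if-f$, so
\[
\E_\mu\Big(\sum_i\bar\phi_i\Big)^2=\|\cL f\|_\mu^2,\qquad
\E_\mu\sum_i\bar\phi_i^{\,2}=\cE_\mu(f),\qquad
\E_\mu\sum_i\|\phi_i\|^2=2\cE_\mu(f).
\]
By Lemma~\ref{lem:AF}, it remains to show that $\E_\mu\cV(\phi)\ge0$.

Fix $i\ne j$ and the other coordinates. Let $\pi_1$ and $\pi_2$ be the marginals of the conditional law of $(\theta_i,\theta_j)$. Write $a_0,b_0$ for the current values and $a_1,b_1$ for the resampled ones. Given $(a_0,b_0)$, the laws of $a_1$ and $b_1$ are $\Gamma(\cdot,b_0)\pi_1$ and $\Gamma(a_0,\cdot)\pi_2$. With $f_{st}=f(a_s,b_t)$, the conditional expectation of the $(i,j)$ term of $\cV(\phi)$ is therefore the integral of $(f_{10}-f_{00})(f_{01}-f_{00})$ against
\[
\prod_{s,t\in\{0,1\}}\Gamma(a_s,b_t)\,\one[\Gamma(a_s,b_t)\le2]\;\pi_1(da_0)\,\pi_1(da_1)\,\pi_2(db_0)\,\pi_2(db_1).
\]
This finite measure is invariant under swapping $a_0$ with $a_1$, and under swapping $b_0$ with $b_1$. The average of the integrand over these four symmetries is $\frac14(f_{11}-f_{10}-f_{01}+f_{00})^2\ge0$.
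\end{proof}

\section{The planted vector}\label{sec:planted}

In this section $\theta$ is the planted vector, so $y-X\theta=\xi$. We prove the following.

\begin{proposition}\label{prop:gaussian}
In the setting of Theorem~\ref{thm:gaussian}, the planted vector is good except with probability $O(d^2e^{-\ell})$.
\end{proposition}

We begin with two lemmas that apply to any design. Put $\zeta_i=\ip{x_i}{\xi}/\|x_i\|$ and $z_i=\theta_i+\zeta_i/\|x_i\|$. The resampled value $a$ of coordinate $i$ has law proportional to
\[
\exp\big(-\tfrac12\|x_i\|^2(a-z_i)^2\big)\,\nu_i(da).
\]
Given $X$, the variable $\zeta_i$ is standard Gaussian and independent of $\theta_i$, so this is the law of $\theta_i$ given $z_i$. In particular, $S_i$ is a function of the triple $(\theta_i,\|x_i\|,\zeta_i)$. Define
\[
\bar S_i=64\log(ed/k)\,\E\min\{1,\theta_i^2\}+\frac{13k}{d},
\qquad
D=12\sum_i\bar S_i+66\ell^2=O\big(k\log(ed/k)+\ell^2\big).
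\]

\begin{lemma}\label{lem:scalar}
For fixed $x_i$ with $\|x_i\|^2\ge1/2$, we have $\E\int e^{u^2/32}\,p_i(du)\le\sqrt2$ and $\E S_i\le\bar S_i$.
\end{lemma}

\begin{proof}
The pairs $(a,z_i)$ and $(\theta_i,z_i)$ have the same law. So $u=(a-z_i)+(z_i-\theta_i)$ is a sum of two centered Gaussian variables, possibly dependent, each of variance at most $2$. By convexity, $\E e^{u^2/32}\le\E e^{g^2/8}=\sqrt2$, where $g\sim N(0,2)$.

Given $z_i$, the variables $a$ and $\theta_i$ are independent and identically distributed. So $\E u^2$ is twice the smallest mean square error of an estimator of $\theta_i$ from $z_i$. As in~\cite{DJ94}, we bound it using the soft threshold $\widehat\theta=\operatorname{sign}(z_i)(|z_i|-\lambda)_+$, with $\lambda^2=4\log(ed/k)$. If $|z_i-\theta_i|\le\lambda$, then $\widehat\theta$ lies between $0$ and $\theta_i$ and within $2\lambda$ of $\theta_i$. As $\widehat\theta$ is $1$-Lipschitz in $z_i$, in general
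\[
|\widehat\theta-\theta_i|\le\min\{|\theta_i|,2\lambda\}+(|z_i-\theta_i|-\lambda)_+ .
\]
The two terms have mean squares at most $4\lambda^2\,\E\min\{1,\theta_i^2\}$ and $8e^{-\lambda^2/4}$. Hence
\[
\E S_i\le\frac1d+16\lambda^2\,\E\min\{1,\theta_i^2\}+\frac{32k}{ed}\le\bar S_i.\qedhere
\]
\end{proof}

Let $S_i'=S_i$ if $S_i\le33\ell$, $\zeta_i^2\le2\ell$ and $\|x_i\|^2\ge1/2$, and let $S_i'=0$ otherwise. If all columns satisfy $\|x_i\|^2\ge1/2$, then Lemma~\ref{lem:scalar}, Markov's inequality and the Gaussian tail bound give
\begin{equation}\label{eqn:G1}
\Pr\big[\text{(G1) holds and $S_i'=S_i$ for all $i$}\;\big|\;X\big]\ge1-4de^{-\ell}.
\end{equation}
The next lemma is the usual factorial moment bound.

\begin{lemma}\label{lem:sum}
Suppose that, under some probability measure, $\E\prod_{i\in J}S_i'\le\prod_{i\in J}2\bar S_i$ for every set $J$ of $\ell$ indices. Then $\Pr[\sum_iS_i'>D]\le e^{-\ell}$.
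\end{lemma}

\begin{proof}
Sum $S'_{i_1}\cdots S'_{i_\ell}$ over ordered tuples of distinct indices. The expectation is at most $(2\sum_i\bar S_i)^\ell\le(D/6)^\ell$. If $\sum_iS_i'>D$, then the sum is at least $(D-33\ell^2)^\ell\ge(D/2)^\ell$. Now apply Markov's inequality.
\end{proof}

\subsection{Gaussian designs}

\begin{proof}[Proof of Proposition~\ref{prop:gaussian}]
The hypothesis on $n$ makes $\ell D/n$ and $\ell^3/n$ both $O(1/C_1)$. Decompose
\[
x_i=\alpha_i\frac{\xi}{\|\xi\|}+r_i\omega_i,
\]
where $r_i\ge0$ and $\omega_i$ is a unit vector orthogonal to $\xi$. By Gaussian and $\chi^2$ tail bounds, except with probability $O(d^2e^{-\ell})$ we have, for all $i\ne j$,
\begin{equation}\label{eqn:typical}
\left|\frac{\|\xi\|^2}n-1\right|\le C\sqrt{\frac\ell n},\qquad
\frac12\le\|x_i\|^2\le2,\qquad
\alpha_i^2\le\frac{2\ell}n,\qquad
|G_{ij}|\le C\sqrt{\frac\ell n}.
\end{equation}
The last bound gives the first part of (G2), and (G1) follows from \eqref{eqn:G1}.

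To bound $\sum_iS_i$, condition only on a vector $\xi$ that satisfies the first bound in \eqref{eqn:typical}. The $3d$ variables $\theta_i$, $\|x_i\|$ and $\zeta_i$ are then independent. The variable $\zeta_i$ is a coordinate of a uniform point on the sphere of radius $\|\xi\|$, so its density at $t$ is at most
\[
\frac{\sqrt n}{\sqrt{2\pi}\,\|\xi\|}\exp\left(-\frac{(n-3)t^2}{2\|\xi\|^2}\right).
\]
For $t^2\le2\ell$, this exceeds the standard Gaussian density by a factor of at most $\exp(C\ell\sqrt{\ell/n})\le2$. So Lemma~\ref{lem:scalar} gives $\E[S_i'\mid\xi]\le2\bar S_i$, and Lemma~\ref{lem:sum} applies by independence. With \eqref{eqn:G1}, we obtain
\begin{equation}\label{eqn:S}
\max_iS_i\le33\ell\qquad\text{and}\qquad\sum_iS_i\le D
\end{equation}
except with probability $O(d^2e^{-\ell})$.

Now condition on values of $\theta$, $\xi$, $(\alpha_i)$ and $(r_i)$ that satisfy \eqref{eqn:S} and the first three bounds in \eqref{eqn:typical}. This fixes the $S_i$, and leaves the $\omega_i$ independent and uniform on the unit sphere of $\xi^\perp$. We have
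\[
G_{ij}=\alpha_i\alpha_j+r_ir_j\ip{\omega_i}{\omega_j}.
\]

Given $\omega_i$, the variables $Y_j=(n-1)\ip{\omega_i}{\omega_j}^2$, for $j\ne i$, are independent. Their moments are at most those of $\chi_1^2$, so $\E e^{tY_j}\le e^{2t}$ for $0\le t\le1/4$. Taking $t=S_j/(132\ell)$ in the $j$th factor shows that $\sum_{j\ne i}S_jY_j\le2D+132\ell^2\le4D$, except with probability $e^{-\ell}$. In that case
\[
\sum_{j\ne i}G_{ij}^2S_j\le\frac{8\ell^2D}{n^2}+\frac{32D}{n-1}\le\frac{c_0}\ell ,
\]
which completes (G2).

For (G3), write $M=M_1+M_2$ according to the two terms of $G_{ij}$. The matrix $M_1$ is a positive semidefinite matrix of rank one with its diagonal removed, so
\[
M_1\succeq-\max_i(S_i\alpha_i^2)\,I\succeq-(66\ell^2/n)\,I .
\]
To bound $M_2$, introduce independent radii $\rho_i>0$ with $(n-1)\rho_i^2\sim\chi^2_{n-1}$, so that the vectors $\rho_i\omega_i$ are Gaussian. Except with probability $de^{-\ell}$, all $\rho_i\ge1/2$. The matrix
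\[
\widehat\Sigma_{ij}=\sqrt{S_iS_j}\,\ip{\rho_i\omega_i}{\rho_j\omega_j}
\]
is the sample covariance of $n-1$ Gaussian vectors with covariance $\Sigma=\operatorname{diag}(S_i)$. By Theorem~\ref{thm:KL} with $t=\ell$ and by \eqref{eqn:S}, we have $\|\widehat\Sigma-\Sigma\|\le C\sqrt{\ell D/n}$ except with probability $e^{-\ell}$. We obtain $M_2$ from $\widehat\Sigma-\Sigma$ by removing the diagonal, which at most doubles the norm, and multiplying on both sides by $\operatorname{diag}(r_i/\rho_i)$. So $\|M_2\|\le C\sqrt{\ell D/n}$. For $C_1$ large, $M\succeq-I/8$, and (G3) follows.
\end{proof}

\section{Glauber dynamics}\label{sec:glauber}

We now turn Proposition~\ref{prop:curvature} into a sampling guarantee. Huang, Mohanty, Rajaraman and Wu~\cite{HMRW25} showed that Poincar\'e inequalities with small additive errors suffice for annealing. Our task is to pass such an inequality from one noise level to the next without letting either its constant or its error grow geometrically.

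Call a Borel set $K$ a \emph{core} of $\mu$ if, for every Borel set $A$,
\begin{equation}\label{eqn:core}
\min\{\mu(K\cap A),\,\mu(K\setminus A)\}\le32\,\cE_\mu(\one_A)+\eps .
\end{equation}
The empty set is always a core. By the Efron--Stein inequality, $\R^d$ is a core of the prior. Put $\eta=540\,d\sqrt\eps$.

\begin{lemma}\label{lem:core}
Let $\mu$ and $\mu'$ be close, and let $K$ be a core of $\mu$. Let $P$ and $\cL$ be the operators of $\mu'$, and suppose that, for all measurable $f:\R^d\to[0,1]$,
\begin{equation}\label{eqn:curv}
\|\cL f\|^2_{\mu'}\ge\tfrac12\cE_{\mu'}(f)-\eps .
\end{equation}
Then
\begin{enumerate}
\item[(a)] $\TV(\mu P^T,\mu')\le3\mu'(K^c)+\eta$, and
\item[(b)] $\mu'$ has a core $K'\subseteq K$ with $\mu'(K\setminus K')\le8\eta$.
\end{enumerate}
\end{lemma}

We first use \eqref{eqn:curv} to recover a good constant in \eqref{eqn:core}, at the price of a larger additive error. We then restore the error by removing a small set, as in expander pruning~\cite{SW19}.

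\begin{proof}
Write $\cE'=\cE_{\mu'}$. Let $f$ take values in $[0,1]$, and put $f_t=P^tf$. As $0\preceq P\preceq I$, inequality \eqref{eqn:curv} gives
\[
\cE'(f_{t+1})\le\cE'(f_t)-\frac1d\|\cL f_t\|^2_{\mu'}\le\Big(1-\frac1{2d}\Big)\cE'(f_t)+\frac\eps d .
\]
Hence $\cE'(f_t)\le(1-\frac1{2d})^t\cE'(f)+2\eps$. Since $\cE'(f)\le d$ and $T=2d\ell$, the function $g=f_T$ satisfies $\cE'(g)\le3\eps$. Using $(I-P^T)^2\preceq I-P^{2T}$ and $I-P^2\preceq2\cL/d$, we also get
\begin{equation}\label{eqn:move}
\|f-g\|_{\mu'}^2\le\sum_{t<T}\big(\|f_t\|_{\mu'}^2-\|f_{t+1}\|_{\mu'}^2\big)\le\frac2d\sum_{t<T}\cE'(f_t)\le4\cE'(f)+8\ell\eps .
\end{equation}

Next we show that $g$ is nearly constant on $K$. Conditional expectation minimizes mean square error. So, with $P_i$ still denoting the operators of $\mu'$, closeness gives
\[
\cE_\mu(g)\le\sum_i\E_\mu(g-P_ig)^2\le2\cE'(g)+d\eps\le7d\eps .
\]
Let $m\in[0,1]$ be a median of $g$ under the restriction of $\mu$ to $K$. Apply \eqref{eqn:core} to the level sets of $g$, and then use \eqref{eqn:dirichlet} and Cauchy--Schwarz:
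\[
\int_K|g-m|\,d\mu\le32\int_0^1\cE_\mu(\one_{g>t})\,dt+\eps\le32\sqrt{d\,\cE_\mu(g)/2}+\eps .
\]
By closeness again,
\begin{equation}\label{eqn:flat}
\int_K|g-m|\,d\mu'\le64\,d\sqrt{7\eps/2}+3\eps\le123\,d\sqrt\eps .
\end{equation}
As $\E_{\mu'}g=\E_{\mu'}f$, we have
\[
|\E_{\mu P^T}f-\E_{\mu'}f|\le\E_\mu|g-m|+\E_{\mu'}|g-m|\le3\,\E_{\mu'}|g-m|+\eps\le3\mu'(K^c)+\eta .
\]
This proves (a).

For (b), combine \eqref{eqn:move} and \eqref{eqn:flat} with $\ell\eps\le\frac32\sqrt\eps$ to obtain
\[
\int_K(f-m)^2\,d\mu'\le8\cE'(f)+\eta/2 .
\]
For $f=\one_A$, since $m^2+(1-m)^2\ge1/2$, this yields
\begin{equation}\label{eqn:weakcore}
\min\{\mu'(K\cap A),\,\mu'(K\setminus A)\}\le16\,\cE'(\one_A)+\eta .
\end{equation}
If $\mu'(K)<8\eta$, take $K'=\emptyset$. Otherwise, call $A$ \emph{admissible} if $\mu'(K\cap A)\le\mu'(K)/2$, and set
\[
\Phi(A)=\mu'(K\cap A)-32\,\cE'(\one_A).
\]
As $\Phi(\emptyset)=0$, there is an admissible $A_0$ such that $\Phi(A_0)$ is non-negative and within $\eps$ of the supremum over admissible sets. By \eqref{eqn:weakcore}, $\mu'(K\cap A_0)\le\frac12\mu'(K\cap A_0)+\eta$, so $\mu'(K\cap A_0)\le2\eta$. We claim that $K'=K\setminus A_0$ is a core of $\mu'$.

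Let $A$ be any Borel set. Replacing it by its complement if necessary, assume $\mu'(K'\cap A)\le\mu'(K'\setminus A)$. If $\mu'(K'\cap A)\ge2\eta$, then the left-hand side of \eqref{eqn:weakcore} is at least $2\eta$, and therefore at most $32\cE'(\one_A)$. It is also at least $\mu'(K'\cap A)$, so we are done. If $\mu'(K'\cap A)<2\eta$, then $\mu'(K\cap(A\cup A_0))\le4\eta$, so $A\cup A_0$ is admissible. By the subadditivity of $\cE'$ on sets,
\[
\eps\ge\Phi(A\cup A_0)-\Phi(A_0)\ge\mu'(K'\cap A)-32\,\cE'(\one_A).\qedhere
\]
\end{proof}

\begin{remark}
The functional $\Phi$ is continuous in $L^1(\mu')$, and admissible sets with $\Phi\ge0$ have $\mu'(K\cap A)\le\mu'(K)/4$. So $A_0$ can be taken to be the first suitable set in a fixed enumeration of the finite unions of rational boxes. This makes the construction measurable in the data.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:gaussian}]
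Say that stage $j$ \emph{succeeds} if $\mu_{j-1}$ and $\mu_j$ are close and the error term of Proposition~\ref{prop:curvature} for $\mu_j$ is at most $\eps$. By Proposition~\ref{prop:gaussian} and \eqref{eqn:bayes}, this error term has expectation $O(d^4e^{-\ell})$. By Markov's inequality and Lemma~\ref{lem:close}, each stage fails with probability $O(d^4\eps)$.

Set $K_0=\R^d$. If stage $j$ succeeds, let $K_j$ be the core of $\mu_j$ that Lemma~\ref{lem:core}(b) produces from $K_{j-1}$. Otherwise let $K_j=\emptyset$. Then $K_j$ is a core of $\mu_j$ and is determined by $\cF_j$. The set $K_{j-1}$ is determined by both $\cF_{j-1}$ and $\cF_j$, so \eqref{eqn:bayes} gives
\[
\E\,\mu_j(K_{j-1}^c)=\Pr[\theta\notin K_{j-1}]=\E\,\mu_{j-1}(K_{j-1}^c).
\]
It follows that
\[
\E\,\mu_j(K_j^c)\le\E\,\mu_{j-1}(K_{j-1}^c)+8\eta+O(d^4\eps),
\]
and hence that $\E\,\mu_j(K_{j-1}^c)=O(Nd^4\sqrt\eps)$ for every $j$.

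Condition on $\cF_N$. Let $\pi_N$ be the law of the output, and let $P_{(j)}$ be the Glauber dynamics for $\mu_j$. Markov kernels contract total variation distance, so
\[
\TV(\pi_N,\mu_N)\le\sum_{j=1}^N\TV\big(\mu_{j-1}P_{(j)}^T,\,\mu_j\big).
\]
We bound a term by Lemma~\ref{lem:core}(a) if its stage succeeds, and by $1$ otherwise. The measure $\mu_N=\mu$ depends only on $(X,y)$, and $\widehat\mu$ is the average of $\pi_N$ over the noise in \eqref{eqn:noising}. By convexity,
\[
\E\,\TV(\widehat\mu,\mu)=O\big(N^2d^4e^{-\ell/4}\big).
\]
As $N=O(n\ell^3\log R)$, this is at most $\delta$ when $C_0$ is large enough.
\end{proof}

\section{General design matrices}\label{sec:general}

The proof of Theorem~\ref{thm:gaussian} used the design only through Lemma~\ref{lem:close} and Proposition~\ref{prop:gaussian}. We proved the first of these for restricted isometries as well. So Theorem~\ref{thm:rip} follows from this analogue of the second, in which again $\sigma=1$.

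\begin{proposition}\label{prop:rip}
In the setting of Theorem~\ref{thm:rip}, the planted vector is good except with probability $O(de^{-\ell})$.
\end{proposition}

\begin{proof}
Put $s=k+\ell$ and $\kappa=c_1/\ell$. All columns satisfy $\|x_i\|^2\ge1/2$, so \eqref{eqn:G1} applies.

For a set $J$ of $\ell$ indices, $(\zeta_i)_{i\in J}$ is a centered Gaussian vector independent of $\theta$, and its covariance has eigenvalues in $[1-3\kappa,1+3\kappa]$. On the cube where all $\zeta_i^2\le2\ell$, its density exceeds the standard Gaussian density by a factor of at most
\[
\big((1-3\kappa)^{-1/2}e^{3\kappa\ell}\big)^\ell\le2^\ell .
\]
So Lemma~\ref{lem:scalar} gives the hypothesis of Lemma~\ref{lem:sum}. Thus (G1) and \eqref{eqn:S} hold except with probability $O(de^{-\ell})$. The rest of the argument is deterministic. Note that $D=O(s\ell)$, because $\log(ed/k)\le\ell$.

Let $G^\circ$ be $X^TX$ with its diagonal removed. Its principal submatrices of size at most $2s$ have norm at most $2\kappa$. In particular $|G_{ij}|\le2\kappa$ for $i\ne j$. In each row of $G^\circ$, the $s$ largest squared entries sum to at most $4\kappa^2$, and so every other squared entry is at most $4\kappa^2/s$. Hence
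\[
\sum_{j\ne i}G_{ij}^2S_j\le4\kappa^2\left(33\ell+\frac Ds\right)=O(c_1^2/\ell),
\]
and (G2) holds when $c_1$ is small.

For (G3), take a unit vector $a\in\R^d$ and put $b_i=\sqrt{S_i}\,a_i$. By \eqref{eqn:S}, $\|b\|_2^2\le33\ell$ and $\|b\|_1^2\le D$. As in~\cite{CRT06}, split $b$ into blocks $b^{(1)},b^{(2)},\dots$ of $s$ entries each, in decreasing order of magnitude. Then $\|b^{(t+1)}\|_2\le\|b^{(t)}\|_1/\sqrt s$, and any two blocks together involve at most $2s$ indices. Therefore
\[
|a^TMa|=|b^TG^\circ b|\le2\kappa\Big(\sum_t\|b^{(t)}\|_2\Big)^2\le2\kappa\Big(\|b\|_2+\frac{\|b\|_1}{\sqrt s}\Big)^2=O(c_1).
\]
For small $c_1$ we get $M\succeq-I/8$, and (G3) follows.
\end{proof}

\section*{AI Methodology}
The results and the text of this paper were produced by an AI model, starting from~\cite{GSZ26}. The proofs have not been refereed or formally verified.

\begin{thebibliography}{GJMPPS26}
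\small

\bibitem[BCDP06]{BCDP06} A.-S. Boudou, P. Caputo, P. Dai Pra and G. Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. \emph{J. Funct. Anal.} 232, 2006.

\bibitem[BDDW08]{BDDW08} R. Baraniuk, M. Davenport, R. DeVore and M. Wakin. A simple proof of the restricted isometry property for random matrices. \emph{Constr. Approx.} 28, 2008.

\bibitem[CPS10]{CPS10} C. Carvalho, N. Polson and J. Scott. The horseshoe estimator for sparse signals. \emph{Biometrika} 97, 2010.

\bibitem[CRT06]{CRT06} E. Cand\`es, J. Romberg and T. Tao. Stable signal recovery from incomplete and inaccurate measurements. \emph{Comm. Pure Appl. Math.} 59, 2006.

\bibitem[DJ94]{DJ94} D. Donoho and I. Johnstone. Ideal spatial adaptation by wavelet shrinkage. \emph{Biometrika} 81, 1994.

\bibitem[GJMPPS26]{GJMPPS26} A. G\"obel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins and L. Schiller. A simple proof of rapid mixing on random regular graphs beyond uniqueness. arXiv:2606.27545, 2026.

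\bibitem[GM93]{GM93} E. George and R. McCulloch. Variable selection via Gibbs sampling. \emph{J. Amer. Statist. Assoc.} 88, 1993.

\bibitem[GSZ26]{GSZ26} H. Guo, D. A. Spielman and X. Zhang. Subgaussian vector balancing by an Ising model. arXiv:2610.18639, 2026.

\bibitem[HMRW25]{HMRW25} B. Huang, S. Mohanty, A. Rajaraman and D. X. Wu. Weak Poincar\'e inequalities, simulated annealing, and sampling from spherical spin glasses. In \emph{STOC}, 2025.

\bibitem[KKO13]{KKO13} Y. Kondratiev, T. Kuna and N. Ohlerich. Spectral gap for Glauber type dynamics for a special class of potentials. \emph{Electron. J. Probab.} 18, 2013.

\bibitem[KL17]{KL17} V. Koltchinskii and K. Lounici. Concentration inequalities and moment bounds for sample covariance operators. \emph{Bernoulli} 23, 2017.

\bibitem[KSTZ25]{KSTZ25} S. Kumar, P. Sarkar, K. Tian and Y. Zhu. Spike-and-slab posterior sampling in high dimensions. In \emph{COLT}, 2025.

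\bibitem[KSTZ26]{KSTZ26} S. Kumar, P. Sarkar, K. Tian and Y. Zhu. High-magnetization sampling at low temperatures: Ising models and Bayesian sparse linear regression. Preprint, 2026. (Title and bound quoted from memory.)

\bibitem[LOS25]{LOS25} J. Lee, J. Oh and J. Seo. Counting homomorphisms in antiferromagnetic graphs via Lorentzian polynomials. Preprint, 2025.

\bibitem[MB88]{MB88} T. Mitchell and J. Beauchamp. Bayesian variable selection in linear regression. \emph{J. Amer. Statist. Assoc.} 83, 1988.

\bibitem[MW24]{MW24} A. Montanari and Y. Wu. Provably efficient posterior sampling for sparse linear regression via measure decomposition. Preprint, 2024.

\bibitem[RV08]{RV08} M. Rudelson and R. Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. \emph{Comm. Pure Appl. Math.} 61, 2008.

\bibitem[SW19]{SW19} T. Saranurak and D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. In \emph{SODA}, 2019.

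\bibitem[XGP25]{XGP25} Z. Xun, S. Gupta and E. Price. Posterior sampling by combining diffusion models with annealed Langevin dynamics. In \emph{NeurIPS}, 2025.

\bibitem[YWJ16]{YWJ16} Y. Yang, M. Wainwright and M. Jordan. On the computational complexity of high-dimensional Bayesian variable selection. \emph{Ann. Statist.} 44, 2016.

\end{thebibliography}

\end{document}
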